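\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\opt}{opt}

\title{Sharper Smoothed Bounds for Online Metric Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coester and Umenberger showed that $k$-server, $k$-taxi and chasing sets of size $k$ have competitive ratios polylogarithmic in $k/\sigma$ when requests in a normed space are $\sigma$-smooth. They left the exponents open. We determine the exponent for chasing small sets, previously known to lie between $1/2$ and $2$: it is $3/2$. Our $\cO(\log^{3/2}(k/\sigma))$-competitive algorithm works in every norm and dimension. The matching lower bound holds on the unit interval, and for all three problems. For $k$-taxi, we also reduce the upper bound from $\cO(\log^5(k/\sigma))$ to $\cO(\log^2(k/\sigma))$. Neither algorithm needs to know $\sigma$. In the worst-case model, our proofs show that chasing sets on $n$ equally spaced points has randomized competitive ratio $\Theta(\log^{3/2}n)$, and that $k$-server on the line has ratio $\Omega(\log^{3/2}k)$.
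\end{abstract}

\section{Introduction}

The competitive ratio compares an algorithm that learns its input piece by piece with the best solution in hindsight. Since it is a maximum over all inputs, it may be determined by constructions that a little noise would destroy. Smoothed analysis~\cite{ST04} asks how much of the difficulty survives such noise.

\subparagraph{Smoothed Problems in Metric Spaces.}
Coester and Umenberger~\cite{CU25} raised this question for $k$-server, $k$-taxi and chasing small sets. In their model, every requested point has density at most $1/\sigma$ relative to the uniform distribution on a ball of a normed space. They round requests to a finite net and run an algorithm for general finite metrics on it. This gives the ratios $\cO(\log(k/\sigma)\log^2k)$, $\cO(\log^5(k/\sigma))$ and $\cO(\log^2(k/\sigma))$, respectively. They also prove a lower bound of $\Omega(\log^{1/2}(k/\sigma))$ for each problem.

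For chasing small sets, results on general metrics do not close this gap. No algorithm beats $\log^2n$ on all $n$-point metrics~\cite{BCR23}. On the other hand, the hard metrics are recursive graphs that embed poorly in low dimension, and for noise of a given radius, $\log(1/\sigma)$ is proportional to the dimension. We use the geometry of the space in both directions and arrive at the exponent $3/2$. The reason for this value is that a path of bounded speed can change its velocity by about $1/\sqrt h$ on each of $h$ scales, but on average by no more. The bound $h\cdot h$ obtained from tree embeddings therefore becomes $h\cdot\sqrt h$.

\subparagraph{Further Related Work.}
Several worst-case bounds have improved since~\cite{CU25}. The deterministic $k$-server conjecture was proved in~\cite{CKZ26}. A preprint of OpenAI~\cite{OAI26} gives an $\cO(\log^2k)$-competitive randomized algorithm on every metric, which supersedes the smoothed $k$-server bound above. Coester, Huang and Poon~\cite{CHP26} gave a $9^{k-1}$-competitive algorithm for $k$-taxi on every metric. On $n$ points with aspect ratio $\Delta$, the best polylogarithmic bound for $k$-taxi that we know of is still $\cO(\log^3\Delta\log^2(nk\Delta))$~\cite{GKP24}. Chasing small sets has ratio $\Theta(k^2)$ on general metrics~\cite{BCR22,BCR23}.

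For chasing sets on $n$ equally spaced points, the bounds we know of are $\cO(\log^2n)$~\cite{FM03} and $\Omega(\log n)$~\cite{BCR23}. The latter paper also gives $\Omega(\log k)$ for $k$-server on the line. Christianson~\cite{Chr26} recently mapped the recursive instances of~\cite{BCR23} into normed spaces in order to study convex body chasing, using two new coordinates per level of recursion.

\subsection{Preliminaries}

We use the model of~\cite{CU25}. The metric space $M$ is a bounded subset of $\R^m$ with an arbitrary norm, $B_M$ is a smallest ball containing it, and $R_M$ is the radius of $B_M$. Requests $r_1,\dots,r_T$ arrive online, and $k\ge2$.

\subparagraph{The Problems.}
In \emph{$k$-server}, a request is a point, to which one of $k$ servers must move. In \emph{$k$-taxi}, it is a pair $(a_t,b_t)$; one of $k$ taxis moves to $a_t$ and is then carried to $b_t$ for free. In \emph{chasing sets}, it is a nonempty set, which a single server must enter. \emph{Chasing small sets} is the case $|r_t|\le k$. The cost is the distance moved, apart from the free rides.

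\subparagraph{Smooth Instances.}
The adversary selects the distribution of $r_t$, or stops, after seeing $r_1,\dots,r_{t-1}$. It never sees the algorithm's random choices. The instance is \emph{$\sigma$-smooth} if each point of $r_t$ has marginal density at most $1/(\sigma\operatorname{vol}B_M)$. An algorithm is $c$-competitive on such instances if its expected cost is at most $c\cdot\E[\opt]$ plus a constant independent of the requests, where $\opt$ is the offline optimum of the realized sequence. Worst-case ratios refer to randomized algorithms and oblivious adversaries.

\subparagraph{Nets and Transportation.}
An \emph{$\eta$-net} is a maximal subset whose pairwise distances exceed $\eta$. By comparing volumes, an $\eta$-net of a subset of a ball of radius $r$ has at most $(1+2r/\eta)^m$ points. The \emph{aspect ratio} of a finite metric is its diameter divided by its smallest positive distance. The \emph{transportation distance} of two distributions is the least expected distance under a coupling. An online algorithm can follow a sequence of distributions at an expected cost equal to the sum of the consecutive transportation distances.

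\subsection{Our Results}

The constants in the following competitive ratios are independent of the norm and the dimension.

\begin{theorem}[Chasing Small Sets]\label{thm:sets}
Chasing small sets has a randomized algorithm that is $\cO(\min\{k^2,\log^{3/2}(k/\sigma)\})$-competitive on $\sigma$-smooth instances, for all $\sigma$ simultaneously.
\end{theorem}

\begin{theorem}[$k$-Taxi]\label{thm:taxi}
The $k$-taxi problem has a randomized algorithm that is $\cO(\min\{9^k,\log^2(k/\sigma)\})$-competitive on $\sigma$-smooth instances, for all $\sigma$ simultaneously.
\end{theorem}

\begin{theorem}[Lower Bound]\label{thm:lb}
Let $M=[0,1]$ and $\sigma=k^{-7}$. Every randomized algorithm for $k$-server, $k$-taxi or chasing small sets has competitive ratio $\Omega(\log^{3/2}(k/\sigma))$ on $\sigma$-smooth instances, even if the requests are independent.
\end{theorem}

Thus Theorem~\ref{thm:sets} is optimal as a function of $k/\sigma$. For $k$-server and $k$-taxi, the optimal exponent lies in $[3/2,2]$, and we do not determine it. Unlike the lower bound of~\cite{CU25}, ours uses distributions that vary with time. We make no claims about running time.

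The proofs also have a consequence outside the smoothed model.\footnote{The preprint~\cite{Chen14} claims an $\cO(\log k)$-competitive algorithm for $k$-server on the line. Theorem~\ref{thm:line} contradicts that claim.}

\begin{theorem}[The Line]\label{thm:line}
Chasing sets on $n$ equally spaced points has worst-case ratio $\Theta(\log^{3/2}n)$. The $k$-server problem on $k+1$ equally spaced points has worst-case ratio $\Omega(\log^{3/2}k)$.
\end{theorem}

\subsection{Organization}
Section~\ref{sec:basic} derives Theorems~\ref{thm:sets} and~\ref{thm:taxi} from two worst-case bounds for finite subsets of $\R^m$. These are proved in Sections~\ref{sec:sets} and~\ref{sec:taxi}. Section~\ref{sec:lb} contains the lower bounds. The last three sections are independent of one another.

\section{Basic Construction}\label{sec:basic}

\subsection{Reduction to Finite Sets}
Let $L=\log_2(8k^2/\sigma)=\Theta(\log(k/\sigma))$ and $\eta=R_M2^{-L/m}$. Smoothness enters our upper bounds only through the following result.

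\begin{proposition}[{\cite[Sections 2 and 3]{CU25}}]\label{prop:cu}
For each of the three problems, $\sigma$-smooth instances satisfy $\E[\opt]\ge\Omega(\eta)\E[T]-\cO(k\eta)$. A worst-case $c$-competitive algorithm on an $\eta$-net of $M$ yields an $\cO(c)$-competitive algorithm on $\sigma$-smooth instances.
\end{proposition}

We supply new algorithms for the net. Let $N\subset\R^m$ be finite with aspect ratio at most $\Delta$, where $\Delta\ge2$.

\begin{proposition}\label{prop:sets}
Under a Euclidean norm, chasing sets on $N$ has worst-case ratio $\cO(m\log^{3/2}\Delta)$.
\end{proposition}

\begin{proposition}\label{prop:taxi}
Under any norm, $k$-taxi on $N$ has worst-case ratio $\cO(m^2\log^2\Delta)$.
\end{proposition}

\subsection{Known $\sigma$}
One can serve each request for at most $2R_M$, which is $\cO(2^{L/m})$-competitive by Proposition~\ref{prop:cu}. This is $\cO(L)$ if $m>L$ or $2^{L/m}<m$. So assume that $m\le L$ and $\log_2m\le L/m$. An $\eta$-net has aspect ratio at most $\Delta=2R_M/\eta$, and $\log_2\Delta\le2L/m$. Proposition~\ref{prop:taxi} then gives the ratio $\cO(L^2)$ for $k$-taxi.

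For chasing small sets, John's theorem provides a Euclidean norm that distorts distances by a factor of at most $\sqrt m$. In this norm, the logarithm of the aspect ratio is at most $3L/m$. Proposition~\ref{prop:sets} gives the ratio
\[
\cO\big(\sqrt m\cdot m\cdot(L/m)^{3/2}\big)=\cO(L^{3/2}).
\]

\subsection{Unknown $\sigma$ and Robustness}
Like~\cite{CU25}, we combine algorithms by multiplicative weights, following Blum and Burch~\cite{BB00}. For $i\ge1$, let $A_i$ be our algorithm for smoothness $2^{-2^i}$. Let $A_0$ be the $\cO(k^2)$-competitive algorithm of~\cite{BCR22} for chasing small sets, or the $9^{k-1}$-competitive algorithm of~\cite{CHP26} for $k$-taxi. Fix their random choices. The number $H=4kR_M$ bounds the distance between any two configurations and, after shortcutting, the cost of any request.

Give $A_i$ the weight $2^{-i-1-C_i/H}$, where $C_i$ is its cost so far, and follow it with probability $q_i$ proportional to this weight. Suppose the next request costs $c_i$ for $A_i$. We serve it for $\bar c=\sum_iq_ic_i$ in expectation and then update the weights. The new probabilities are at least $q_i(1-c_i/H)$, so switching costs at most another $\bar c$. The total weight, initially $1$, is multiplied by at most $1-\bar c/(2H)$. Comparing it with the weight of $A_i$ bounds our total cost by $4C_i+4(i+1)H$, for every $i$. Taking $i=0$, or the least $i\ge1$ with $2^{-2^i}\le\sigma$, proves Theorems~\ref{thm:sets} and~\ref{thm:taxi}.

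\section{Chasing Small Sets}\label{sec:sets}

We prove Proposition~\ref{prop:sets}, writing $|\cdot|$ for the Euclidean norm. We view each possible offline solution as a curve whose time parameter is its cost. Pieces of these curves are grouped into a tree of thin, moving tubes. Requests delete leaves of this tree, and the algorithm stays at a surviving leaf that is approximately earliest.

\subsection{Following a Shrinking Set of Leaves}
The first lemma uses the shifted entropy and the recursive gluing familiar from task systems on trees~\cite{BCLL21,CL22}.

\begin{lemma}\label{lem:tree}
Consider a rooted tree with all leaves at depth $h\ge1$ and at most $n$ children per node, where $n\ge2$. Let $\rho_j=2^{-j}\rho_0$ and $0<\lambda\le1$. Each leaf $\ell$ has a location $x(\ell)$ and a value $U(\ell)$, and the values lie in an interval of length $H\ge\rho_0$. Suppose that
\begin{equation}\label{eq:close}
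|x(\ell)-x(\ell')|\le13\rho_j+|U(\ell)-U(\ell')|
\end{equation}
whenever $\ell,\ell'$ have a common ancestor at depth $j$. Then each nonempty set $S$ of leaves has a distribution $\mu_S$ on $S$ such that:
\begin{enumerate}
\item[(a)] If $\mu_S(\ell)>0$, $\ell'\in S$, and $\ell,\ell'$ have a common ancestor at depth $j$, then $U(\ell)\le U(\ell')+\lambda\rho_j$.
\item[(b)] For $S_1\supseteq S_2\supseteq\cdots$, following the locations under $\mu_{S_1},\mu_{S_2},\dots$ costs $\cO(hH\log n/\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eps_j=\lambda\rho_j/8$, $\kappa=1+224\ln n/\lambda$ and $C_j=1+(h-j)\kappa$. Given any real vector $z$ indexed by the leaves, we define for each node $v$ a number $V_v$ and a distribution $\mu_v$ on the pairs $(\ell,z_\ell)$ with $\ell$ below $v$. At a leaf, $V_\ell=z_\ell$. At a node $v$ of depth $j<h$, let $\tau=\eps_j/\ln n$ and choose $\Lambda$ so that the numbers
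\[
q_c=\big(e^{(\Lambda-V_c)/\tau}-1/n\big)_+
\]
sum to $1$ over the children $c$. By the first-order conditions, $q$ minimizes the convex function
\begin{equation}\label{eq:reg}
\sum_cq_cV_c+\tau\sum_c\int_0^{q_c}\ln(y+1/n)\,dy
\end{equation}
over probability vectors. Call the minimum $W$, and set
\[
\mu_v=\sum_cq_c\mu_c,\qquad V_v=(\kappa\Lambda+C_{j+1}W)/C_j.
\]

\emph{Support.} We have $|\ln(y+1/n)|\le\ln n$ on $[0,1]$. Hence $|V_c-\Lambda|\le\eps_j$ whenever $q_c>0$, and $\Lambda$, $W$ and $V_v$ are all within $\eps_j$ of $\min_cV_c$. Let $z_v$ be the least entry of $z$ below $v$. By induction, $|V_v-z_v|\le2\eps_j$. In particular, $|V_c-z_c|\le\eps_j$ and $\Lambda\le z_v+2\eps_j$. So $q_c>0$ implies $z_c\le\Lambda+2\eps_j\le z_v+4\eps_j$. A second induction gives
\begin{equation}\label{eq:supp}
z_v\le z_\ell\le z_v+8\eps_j\quad\text{on the support of }\mu_v.
\end{equation}

\emph{Movement.} Define the distance of pairs $(\ell,y),(\ell',y')$ as $|y-y'|$, plus $13\rho_i$ if $\ell\ne\ell'$ and their lowest common ancestor has depth $i$. This is a metric. Let $z'\ge z$ coordinatewise, and use primes for the quantities defined from $z'$. We claim that the transportation distance of $\mu_v$ and $\mu_v'$ is at most $C_j(V_v'-V_v)$. This is clear at leaves.

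At an inner node, induction gives $V_c'\ge V_c$, so $\delta=\Lambda'-\Lambda\ge0$. If $q_c'>0$, then $q_c+1/n\ge(q_c'+1/n)e^{-\delta/\tau}$. Therefore
\[
\sum_c(q_c'-q_c)_+\le\min\{1,2\delta/\tau\}.
\]
Also, $q_c'>0$ implies $z_c\le V_c'+\eps_j\le\Lambda'+2\eps_j\le z_v+4\eps_j+\delta$. By~\eqref{eq:supp}, both $\mu_v$ and $\sum_cq_c'\mu_c$ are supported on values in $[z_v,z_v+8\eps_j+\delta]$. Their transportation distance is thus at most
\[
\min\{1,2\delta/\tau\}\cdot(14\rho_j+\delta)\le\kappa\delta.
\]
Continuing from $\sum_cq_c'\mu_c$ to $\mu_v'$ costs at most $C_{j+1}\sum_cq_c'(V_c'-V_c)$. This is at most $C_{j+1}(W'-W)$, as one sees by inserting $q'$ into~\eqref{eq:reg}. The two costs add up to the claimed bound.

\emph{Conclusion.} Given $S$, take $z_\ell=U(\ell)$ on $S$ and $z_\ell=\max U+2\rho_0$ elsewhere. Let $\mu_S$ be the distribution at the root. By~\eqref{eq:supp}, it is supported on $S$ and satisfies (a). As $S$ shrinks, $z$ increases. By~\eqref{eq:close}, the metric on pairs dominates the distance of locations. The claim therefore telescopes to a total cost of at most $C_0(H+4\eps_0)$, which proves (b).
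\end{proof}

\subsection{The Tree of Tubes}
Scale $N$ so that its nonzero distances lie in $[1,\Delta]$, and put the origin at the server's starting point. Let $h$ be the least positive integer with $2^h/(8\sqrt h)\ge\Delta$, so $h=\cO(\log\Delta)$. Set
\[
\theta=\frac1{8\sqrt h},\qquad D=2^h,\qquad D_j=2^{h-j},\qquad\rho_j=\theta D_j.
\]
A \emph{walk} starts at $0$ and visits a sequence of points of $N$. It covers a hop of length $d$ in $\lceil d\rceil\le2d$ time units at constant velocity, completes its last hop before time $D$, and then rests. There are finitely many walks, and each is a $1$-Lipschitz curve $\gamma\colon[0,D]\to\R^m$. A \emph{stop} is a pair $(\gamma,s)$ with $s\in\{0,\dots,D-1\}$ and $\gamma(s)\in N$.

For each walk we construct nested partitions of $[0,D)$ into half-open intervals, called its \emph{pieces} of levels $0,\dots,h$. A level-$j$ piece is assigned to a node $v$ of depth $j$ in a tree shared by all walks. The node has a velocity $u_v$ with $|u_v|\le1$, an anchor $o_v$, and a time $t_v$ that is a multiple of $D_j$. Throughout the piece we will have
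\begin{equation}\label{eq:tube}
t_v\le s<t_v+D_j\qquad\text{and}\qquad|\gamma(s)-su_v-o_v|\le3\rho_j.
\end{equation}
The only level-$0$ piece is $[0,D)$. It is assigned to the root, whose data are all zero. This satisfies~\eqref{eq:tube} since $\rho_0\ge\Delta$.

To refine a level-$(j-1)$ piece assigned to $v$, let $y(s)=\gamma(s)-su_v$ and scan from left to right. A new piece starting at $a$ ends at the first $b>a$ such that $|y(b)-y(a)|=\rho_j$, or $b$ is a multiple of $D_j$, or the old piece ends. It is \emph{full} if the first condition holds. As $y$ is $2$-Lipschitz, there are finitely many pieces. Label $[a,b)$ by the following triple $(t,p,w)$.
\begin{itemize}
\item $t=D_j\lfloor a/D_j\rfloor$.
\item $p$ is a point nearest to $y(a)$ in a fixed $(\rho_j/8)$-net of the ball of radius $6\rho_j$ around $o_v$.
\item If the piece is full, $w$ is a point nearest to $(y(b)-y(a))/\rho_j$ in a fixed $\frac12$-net of the unit sphere. Otherwise $w=0$.
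\end{itemize}
The children of $v$ correspond to the labels, so there are $2^{\cO(m)}$ of them. For the child $c$ with label $(t,p,w)$, let $u_c$ be the projection of $u_v+\theta w$ onto the unit ball. This is a step of projected gradient descent~\cite{Zin03}, taken from one scale to the next. Put $\delta_c=u_c-u_v$, $t_c=t$ and $o_c=p-t\delta_c$. Then $|\delta_c|\le\theta$, and~\eqref{eq:tube} is preserved because
\[
|\gamma(s)-su_c-o_c|=|y(s)-p-(s-t)\delta_c|\le\tfrac98\rho_j+\rho_j.
\]

Next we define a corrected notion of time. Associate with $c$ the affine function
\begin{equation}\label{eq:f}
f_c(x,s)=-\ip{\delta_c}{x-su_v-p}-\tfrac12\theta^2(s-t_c).
\end{equation}
On a piece assigned to $c$ we have $|f_c(\gamma(s),s)|\le2\theta\rho_j$. For any node $v$, let $F_v(x,s)=3s+\sum_cf_c(x,s)$, summing over the non-root nodes on the path to $v$, including $v$. Then $F_v(x,s)=\alpha_vs-\ip{u_v}x+\text{const}$, where
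\begin{equation}\label{eq:alpha}
\alpha_v=3+\tfrac12|u_v|^2-\tfrac12\sum_c\big(|\delta_c|^2+\theta^2\big)\ge3-h\theta^2\ge2.
\end{equation}
It is this inequality that restricts $\theta$ to order $1/\sqrt h$. Define $U_\gamma(s)=F_\ell(\gamma(s),s)$, where $\ell$ is the node of the level-$h$ piece of $\gamma$ containing $s$.

\begin{lemma}\label{lem:jump}
If $s'<s$ lie in different level-$j$ pieces of $\gamma$, then $U_\gamma(s)>U_\gamma(s')+\theta\rho_j/4$.
\end{lemma}
\begin{proof}
By~\eqref{eq:alpha}, $U_\gamma$ is strictly increasing within each level-$h$ piece. It suffices to show that it jumps up by at least $\theta\rho_j/4$ at a breakpoint whose coarsest level is $j$.

Consider a full level-$i$ piece $[a,b)$ with node $c$ and parent $v$. Its average velocity $z=(\gamma(b)-\gamma(a))/(b-a)$ lies in the unit ball. Since $u_c$ is a projection, $\ip{\theta w-\delta_c}{z-u_c}\le0$, and so
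\[
\ip{\delta_c}{z-u_v}\ge\theta\ip w{z-u_v}+|\delta_c|^2-\theta|\delta_c|\ge\theta\ip w{z-u_v}-\theta^2/4.
\]
Multiply by $b-a\le D_i$ and use $\ip w{y(b)-y(a)}\ge\frac78\rho_i$. This gives $\ip{\delta_c}{y(b)-y(a)}\ge\frac58\theta\rho_i$.

At the start of any level-$i$ piece, the first term of~\eqref{eq:f} has absolute value at most $\theta\rho_i/8$. At the end it is therefore at most $-\theta\rho_i/2$ if the piece is full, and it is $0$ otherwise. The second term jumps up by $\theta\rho_i/2$ at multiples of $D_i$ and is continuous elsewhere. So the level-$i$ summand of $U_\gamma$ always jumps by at least $-\theta\rho_i/8$. After a full piece or at a multiple of $D_i$, it jumps by at least $\frac38\theta\rho_i$. One of these two cases applies at the coarsest level $j$, and coarser summands are continuous. The total jump is at least $\frac38\theta\rho_j-\sum_{i>j}\theta\rho_i/8\ge\theta\rho_j/4$.
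\end{proof}

A node \emph{contains} the stops in the pieces assigned to it. Discard all nodes that contain no stop. Since $D_h=1$ and $6\rho_h<1$, all stops $(\gamma,s)$ in a leaf $\ell$ have the same $s$ and the same $\gamma(s)$, by~\eqref{eq:tube}. Hence $x(\ell)=\gamma(s)$ and $U(\ell)=U_\gamma(s)$ are well defined.

\begin{lemma}\label{lem:close}
These locations and values satisfy~\eqref{eq:close}, and the values lie in an interval of length $4D$.
\end{lemma}
\begin{proof}
Let $\ell,\ell'$ lie below a node $v$ of depth $j$, and let $s,s'$ be their times. By~\eqref{eq:tube}, $x(\ell)-x(\ell')=(s-s')u_v+e$ with $|e|\le6\rho_j$. Thus
\[
F_v(x(\ell),s)-F_v(x(\ell'),s')=(\alpha_v-|u_v|^2)(s-s')-\ip{u_v}e,
\]
where $\alpha_v-|u_v|^2\ge1$. At both leaves, $U$ differs from $F_v$ by at most $\sum_{i>j}2\theta\rho_i\le2\theta\rho_j$. It follows that $|s-s'|\le|U(\ell)-U(\ell')|+7\rho_j$, which gives~\eqref{eq:close}. For the second claim, note that $|U(\ell)-3s|\le2\theta\rho_0\le D/2$.
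\end{proof}

\subsection{The Algorithm}
\begin{proof}[Proof of Proposition~\ref{prop:sets}]
We work in phases, building the tree anew at the start of each. Number the requests of a phase from $1$. Let $s_0(\gamma)=0$. Let $s_t(\gamma)$ be the least $s\ge s_{t-1}(\gamma)$ such that $(\gamma,s)$ is a stop with $\gamma(s)\in r_t$, or $\infty$ if there is none. Let $S_t$ consist of the leaves containing a stop $(\gamma,s)$ with $s\ge s_t(\gamma)$. These sets decrease with $t$. While $S_t\ne\emptyset$, we follow $\mu_{S_t}$ from Lemma~\ref{lem:tree} with $\lambda=\theta/8$. When $S_t=\emptyset$, we move to a deterministically chosen point of $r_t$ and end the phase.

To see that requests are served, let $\mu_{S_t}(\ell)>0$ and take a stop $(\gamma,s)$ in $\ell$ with $s\ge s_t(\gamma)$. If $s>s_t(\gamma)$, then $(\gamma,s_t(\gamma))$ lies in another leaf $\ell'\in S_t$. Let their lowest common ancestor have depth $j$. The two stops lie in different level-$(j+1)$ pieces, so $U(\ell)>U(\ell')+\lambda\rho_j$ by Lemma~\ref{lem:jump}. This contradicts Lemma~\ref{lem:tree}(a). Hence $s=s_t(\gamma)$ and $x(\ell)\in r_t$.

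By Lemmas~\ref{lem:tree}(b) and~\ref{lem:close}, a phase costs at most $2\Delta+\cO(hDm/\theta)=\cO(mh^{3/2}D)$. Suppose an offline solution pays $C$ during a completed phase. Moving from the origin through its positions takes time at most $2(\Delta+C)$. If this were less than $D$, we would have a walk with $s_t(\gamma)<\infty$ for all $t$ in the phase. So $C\ge D/2-\Delta\ge D/4$. The last phase is absorbed by the additive constant.
\end{proof}

\section{$k$-Taxi}\label{sec:taxi}

We prove Proposition~\ref{prop:taxi}. The algorithm draws a random price for each point once, and always occupies the configuration that minimizes work function plus price. This is a form of following the perturbed leader~\cite{KV05}. Bounding movement by integrating the gradient of the conjugate work function is an idea from Sellke's analysis of convex body chasing~\cite{Sel20}.

\subsection{Work Functions with Prices}
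Write a configuration in a finite metric as a vector $y$ of taxi counts, and let $e_x$ be the unit vector of the point $x$. Let $w_t(y)$ be the least cost of serving the first $t$ requests and ending in $y$. For a price vector $p$, put
\[
\Phi_t(p)=\min_y\big(w_t(y)+\ip py\big),\qquad G_t(p)=\min_{y:\,y_{a_t}\ge1}\big(w_{t-1}(y)+\ip py\big)-\Phi_{t-1}(p)\ge0.
\]
Call $p$ \emph{admissible} if $|p_x-p_{x'}|<d(x,x')$ for all $x\ne x'$. For such $p$, an empty run always costs more than it saves in price. So the initial configuration $y_0$ is the minimizer in $\Phi_0$, and the minimizers in $\Phi_t$ arise from the constrained minimizers in $G_t$ by carrying a taxi from $a_t$ to $b_t$. Following these minimizers is therefore a valid online algorithm, and
\begin{equation}\label{eq:phi}
\Phi_t(p)=\Phi_{t-1}(p)+G_t(p)+p_{b_t}-p_{a_t}.
\end{equation}

\begin{lemma}\label{lem:price}
\begin{enumerate}
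\item[(a)] Every admissible $p$ satisfies $\sum_tG_t(p)\le2\opt$.
\item[(b)] For almost every $p$, there is a point $c$ with $\nabla G_t(p)=e_{a_t}-e_c$. If $p$ is also admissible, the algorithm pays $d(a_t,c)$ at time $t$.
\item[(c)] If $p'_{a_t}-p'_x\ge p_{a_t}-p_x$ for all $x$, then $G_t(p')\ge G_t(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let an optimal solution end in $y^*$. Summing~\eqref{eq:phi} gives
\[
\sum_tG_t(p)\le\opt+\Big(\ip p{y^*-y_0}-\sum_t(p_{b_t}-p_{a_t})\Big).
\]
The bracket is the change in price along that solution's empty runs, which is at most $\opt$.

(b) Write $a=a_t$ and $w=w_{t-1}$. Outside finitely many hyperplanes, the unconstrained minimizer $y$ and the constrained minimizer $y'$ are unique, and $\nabla G_t=y'-y$. If $y_a\ge1$, then $y'=y$ and we take $c=a$.

Otherwise we use the alternating path argument behind quasiconvexity~\cite{KP95}. The value $w(y)$ is the cost of a cheapest perfect matching from the initial positions and past drop-offs to the past pick-ups and the points of $y$, where $b_i$ may be matched to $a_j$ only if $i<j$. Superimpose optimal matchings for $y$ and $y'$, identifying the common points of these multisets. The alternating path that starts at a copy of $a$ in $y'$ ends at a point $c$ of $y\setminus y'$. Exchanging its edges gives
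\[
w(y+e_a-e_c)+w(y'-e_a+e_c)\le w(y)+w(y').
\]
This remains true with prices added. Since $y$ is a minimizer, $y+e_a-e_c$ is at least as good as $y'$. By uniqueness it equals $y'$.

(c) The function $G_t$ is continuous and piecewise linear. By (b), each of its linear pieces is nondecreasing in the direction $p'-p$.
\end{proof}

\subsection{Random Prices on a Tree}

\begin{lemma}\label{lem:hst}
Consider a tree with all leaves at depth $h$ and at most $n$ children per node, in which the edge above a node of depth $j$ has length $8^{-j}$. On its leaves, $k$-taxi has a $16h\ln(2n)$-competitive algorithm.
\end{lemma}
\begin{proof}
For a vector $\xi$ indexed by the non-root nodes, let the price of a leaf be the sum of $8^{-\operatorname{depth}(v)}\xi_v$ over the nodes $v$ on the path to it. These prices are admissible if all entries of $\xi$ lie in $[0,3/2]$. We write $G_t(\xi)$ for the resulting value of $G_t$.

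Let $A=\frac43\ln(2n)$. Draw the $\xi_v$ independently from $[0,1]$ with density $f(s)=Ae^{-As}/(1-e^{-A})$. The prices then have a joint density, so Lemma~\ref{lem:price}(b) applies almost surely. Let $v_1,\dots,v_h$ be the path to $a_t$. The derivative $\partial G_t/\partial\xi_{v_j}$ is $0$ if $c$ lies below $v_j$, and $8^{-j}$ otherwise. Hence the algorithm pays
\begin{equation}\label{eq:taxicost}
d(a_t,c)=2\sum_{j=1}^h\partial G_t/\partial\xi_{v_j}.
\end{equation}

Fix $j$, and number the children of every node from $1$. For $0\le i\le j$, obtain $\xi^i$ from $\xi$ by overwriting depths $i+1,\dots,j$: a node of depth $l$ gets $3/2$ if it has the same number as $v_l$, and $0$ otherwise. Thus $\xi^j=\xi$. Let $H_{t,i}=\E[G_t(\xi^i)]$. For $i\ge1$, let $K_{t,i}$ be the same expectation with the entry of $v_i$ set to $3/2$, and put $K_{t,0}=0$. Since $f'=-Af$, $f(1)\le2Ae^{-A}$, and $G_t$ is nonnegative and nondecreasing in $\xi_{v_j}$, integration by parts gives
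\begin{equation}\label{eq:parts}
\E[\partial G_t/\partial\xi_{v_j}]\le A\,\E[G_t(\xi)]+2Ae^{-A}K_{t,j}.
\end{equation}

We claim that for $1\le i\le j$,
\begin{equation}\label{eq:rec}
K_{t,i}\le e^{A/4}H_{t,i-1}+e^{-3A/4}K_{t,i-1}.
\end{equation}
Start from the vector defining $K_{t,i}$, overwrite depth $i$ as well and, if $i\ge2$, add $1/4$ to the entry of $v_{i-1}$. No difference $p_{a_t}-p_x$ decreases. Indeed, it is unchanged for $x$ below $v_i$, and the entries of the siblings of $v_i$ drop to $0$. For any other $x$, the price $p_x$ rises by at most $\frac32\cdot8^{-i}$, while $p_{a_t}$ rises by $2\cdot8^{-i}$. By Lemma~\ref{lem:price}(c), $G_t$ does not decrease. For $i=1$ this gives $K_{t,1}\le H_{t,0}$. For $i\ge2$, the shifted entry has density at most $e^{A/4}f$ on $[0,1]$. It exceeds $1$ with probability at most $e^{-3A/4}$, and in that case we raise it to $3/2$. This proves~\eqref{eq:rec}.

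As $e^{3A/4}=2n$, iterating~\eqref{eq:rec} yields $e^{-A}K_{t,j}\le\sum_{i<j}(2n)^{-(j-i)}H_{t,i}$. For fixed $\xi$, the vector $\xi^i$ takes at most $n^{j-i}$ values as $t$ varies. Applying Lemma~\ref{lem:price}(a) to each of them gives $\sum_tH_{t,i}\le2n^{j-i}\opt$. Hence $\sum_te^{-A}K_{t,j}\le2\opt$, and~\eqref{eq:parts} sums over $t$ to at most $6A\opt$. By~\eqref{eq:taxicost}, the expected cost is at most $12hA\opt$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:taxi}]
The set $N$ has doubling dimension $\cO(m)$. For such a metric, Talwar's decomposition~\cite{Tal04} is a random sequence of nested partitions with the following properties. Clusters at scale $2^i$ have diameter $\cO(2^i)$, each splits into $2^{\cO(m)}$ clusters at the next scale, and points $x,y$ are separated at scale $2^i$ with probability $\cO(m)\,d(x,y)/2^i$. Keep every third scale. Up to a common scaling of the edges, this gives a tree as in Lemma~\ref{lem:hst} with $h=\cO(\log\Delta)$ and $n=2^{\cO(m)}$. It dominates the distances of $N$ and stretches each by $\cO(mh)$ in expectation. Running the algorithm of Lemma~\ref{lem:hst} on it is $\cO(mh)\cdot\cO(mh)$-competitive.
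\end{proof}

\section{Lower Bound}\label{sec:lb}

The core of this section is the following statement.

\begin{proposition}\label{prop:lb}
For all large $n$, there are a number $F\ge1$ and a random sequence of at most $n^2$ set requests on $\{0,\dots,n-1\}$ with the following properties. The offline cost is always at most $F$, every online algorithm pays $\Omega(F\log^{3/2}n)$ in expectation, and the last request consists of the starting point alone.
\end{proposition}

We build on the races of Bubeck, Coester and Rabani~\cite{BCR23}: two recursive instances advance in random order, and the one that advanced more is deleted. Their device of letting the algorithm escape for a fee is also used below. Over $h$ levels, races gain a factor of $h^2$. What is new is a placement of all races on one line that costs the offline solution only a factor of $\sqrt h$. For this, the two sides of each race must stay synchronized.

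\subsection{A Token Game}
Let $B=101$, let $K$ be a large integer constant, and let $\nu_0=2K^2$. Divide the levels $1,2,\dots$ into consecutive \emph{blocks}, numbered from $0$. Block $i$ has $2\ell$ levels $g+1,\dots,g+2\ell$, where $\ell=2^{\lfloor i/K\rfloor}$. Its last $\ell$ levels are \emph{active}. For a level $j$ in this block, write $g(j)=g$ and $\ell(j)=\ell$. An active level $j$ is preceded by at least $K(\ell(j)-1)$ active levels. We use $h=2K(2^p-1)$ levels for an integer $p$. Half of them are active, and the sum of $\sqrt\ell$ over their blocks is $\cO(\sqrt h)$.

The game is played on \emph{tokens}, each of which has a clock. A step does one of three things. It may \emph{advance} one clock by $1/\nu_0$. It may \emph{split} a token in two, starting a \emph{race} of some level $j$, whose sides $+$ and $-$ consist of the descendants of the two copies. Or it may end a race by \emph{deleting} one side. After seeing each step, a player must occupy a token. Staying with its token, or with a copy of it, costs $1/2$ if that token advances and nothing otherwise. Changing to a token from which it was separated by a level-$j$ race costs $B^{j-1}$.

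A \emph{level-$j$ run} is a random sequence of steps leading from a single token with clock $0$ to a single token with clock $B^j$. Its steps are grouped into \emph{rounds}. The end of each round is announced, together with whether the round is \emph{marked}. Let $\nu_j$ be the expected number of marks. A level-$0$ run consists of $\nu_0$ advances, each a marked round.

For $j\ge1$, cut $[0,B^j]$ into $B$ equal \emph{slots} and traverse them by independent, shifted level-$(j-1)$ runs, called \emph{subruns}. Each round of a subrun becomes an \emph{ordinary} round. If it was marked, it keeps its mark with probability $1/B$, independently. If $j$ is active, the middle slot is instead traversed as follows.
\begin{enumerate}
\item Split the token, in an unmarked round. Give each side its own independent subrun. Draw $q=\lfloor\nu_{j-1}/(4B)\rfloor$ independent uniform signs $\chi_1,\dots,\chi_q$, initially hidden.
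\item For $r=1,\dots,q$, play a \emph{race round}: reveal $\chi_r$ and execute the subrun of side $\chi_r$ until it has produced $2B$ further marks. \emph{Abort} this stage immediately after any step that finishes a subrun or makes two clocks on opposite sides differ by more than $B^{j-1}/(4\ell(j))$. Mark the race round with probability $(1-3\pi)_+$, using a fresh coin. Here $\pi$ is the probability of an abort in this round, conditioned on the history before $\chi_r$ is revealed.
\item Delete the side that occurs more often in the whole sequence $\chi_1,\dots,\chi_q$, or side $-$ in a tie. If the surviving subrun was interrupted within a round, complete that round. These steps form one unmarked round. The survivor's remaining rounds become ordinary rounds.
\end{enumerate}
Note that the choice of the survivor is independent of both subruns, even after an abort.

\begin{lemma}\label{lem:player}
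In a level-$h$ run, every player pays at least $B^{h-1}\nu_h/3$ in expectation.
\end{lemma}
\begin{proof}
Let $c_j=B^{j-1}/3$. Allow the player of a level-$j$ run to quit at any time for a fee of $3c_j$. We show by induction that, given the history before a round which the player enters, its expected cost in the round is at least $c_j$ times the probability of a mark. Summing over rounds then proves the lemma. The induction hypothesis applies inside a subrun because, given the subrun's past, everything else the player has seen is independent of its future.

At level $0$ the player pays at least $\min\{1/2,3c_0\}\ge c_0$. An ordinary round has $1/B$ times the marking probability of the underlying round, and $c_j=Bc_{j-1}$, so the claim is inherited. Only race rounds remain.

With probability $1/2$, the sign $\chi_r$ is the side of the player. Condition on this. Changing sides costs $3c_j$, so we may count it as quitting. We also force the player to quit upon an abort. Now the player either stays for $2B$ marks of the subrun or pays the fee $3c_j\ge3c_{j-1}+2c_j$. Apply the induction hypothesis to each round of the subrun that the player enters. Its expected cost is at least
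\[
2Bc_{j-1}\Pr[\text{no quit}]+2c_j\Pr[\text{quit}]=2c_j.
\]
Removing the conditioning and refunding the forced fees leaves at least $c_j-3c_j\pi$. As costs are nonnegative, the claim follows.
\end{proof}

\begin{lemma}\label{lem:growth}
If $K$ is a sufficiently large constant, then $\nu_h\ge(h/600)^2$.
\end{lemma}
\begin{proof}
The \emph{discrepancy} $Y_j$ of a level-$j$ run is the maximum, over all moments and all tokens then present, of
\[
\big|\text{number of marks so far}-\nu_j\cdot\text{clock}/B^j\big|.
\]
Write $\|Y\|_2=(\E Y^2)^{1/2}$. We prove by induction that
\begin{enumerate}
\item[(i)] $\sqrt{\nu_j}\ge\sqrt{\nu_{j-1}}+1/300$ if $j$ is active, and $\nu_j=\nu_{j-1}$ otherwise;
\item[(ii)] $\|Y_j\|_2\le C\sqrt{\nu_j}$.
\end{enumerate}
The constant $C$, like all constants in this proof, is independent of $K$. Statement (i) implies the lemma. We have $Y_0\le1$. Now fix $j\ge1$ and write $\nu=\nu_{j-1}$. For inactive $j$, statement (i) is immediate, and (ii) follows from the argument below with the race terms omitted. So let $j$ be active. By induction, $\sqrt\nu\ge K\ell(j)/300$.

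Let $S_r=\chi_1+\dots+\chi_r$ and $S^*=\max_{r\le q}|S_r|$. The inequalities of Doob and Khintchine give $\|S^*\|_2\le2\sqrt q$ and $\E|S_q|\ge\sqrt{q/2}$. Once $r$ race rounds have begun, side $\pm$ has been selected $(r\pm S_r)/2$ times. Until ordinary rounds resume, the number $M_\pm$ of marks produced by its subrun therefore satisfies
\begin{equation}\label{eq:sync}
|M_\pm/B-r|\le S^*+2.
\end{equation}
Let $X$ be the number of unmarked race rounds. The expected sum of their abort probabilities $\pi$, taken over all race rounds, is $\Pr[\text{abort}]$. Hence $\E X\le3$ and $\E X^2\le3q$.

\emph{Aborts are rare.} By (ii) and Chebyshev's inequality, there is a constant $a$ such that, with probability at least $0.99$, the discrepancies of both racing subruns and the number $B(S^*+2)$ are at most $a\sqrt\nu$. Suppose this holds. Each subrun has at least $\nu-a\sqrt\nu>\nu/2\ge2Bq$ marks in total, so neither finishes during the race. By~\eqref{eq:sync}, clocks on opposite sides differ by at most $4aB^{j-1}/\sqrt\nu$. For large $K$ this is at most $B^{j-1}/(4\ell(j))$. Thus $\Pr[\text{abort}]\le0.01$.

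\emph{Proof of (i).} The $B$ subruns that are not deleted are independent level-$(j-1)$ runs. Let $R$ be the number of race rounds, and let $M'$ be the number of marks of the surviving subrun when ordinary rounds resume. Then
\[
\nu_j=\nu+\E[R-M'/B]-\E X.
\]
Without an abort, $R-M'/B=|S_q|$. In any case, $|R-M'/B|\le S^*+2$. So $|\nu_j-\nu|=\cO(\sqrt\nu)$, and by Cauchy--Schwarz,
\[
\nu_j-\nu\ge\E|S_q|-\tfrac1{10}\|2S^*+2\|_2-3\ge0.3\sqrt q-4\ge\sqrt\nu/120
\]
for large $K$. This implies (i).

\emph{Proof of (ii).} For a token with clock $s$, let $Q$ count the marks so far in its subrun and in the undeleted subruns of earlier slots. Let $n_i$ be the total number of marks of the undeleted subrun in slot $i$. Then $|Q-\nu s/B^{j-1}|\le Z$, where
\[
Z=\max_{l\le B}\Big|\sum_{i\le l}(n_i-\nu)\Big|+\text{the largest discrepancy of the at most $B+1$ subruns}.
\]
The variables $n_i-\nu$ are independent and centered, and each is bounded in absolute value by the discrepancy of its subrun. By Doob's inequality,
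\[
\|Z\|_2\le\big(2\sqrt B+\sqrt{B+1}\big)C\sqrt\nu\le BC\sqrt\nu/3.
\]
Let $\Theta$ be the largest deviation of the number of successes among the first $l$ mark-keeping coins from $l/B$, over $l\le\sum_in_i$. These coins are independent of the subruns, so $\|\Theta\|_2\le2\sqrt\nu$. By~\eqref{eq:sync}, the number of level-$j$ marks so far is within $\Theta+S^*+X+3$ of $Q/B$. Consequently,
\[
Y_j\le Z/B+\Theta+S^*+X+3+|\nu_j-\nu|.
\]
Thus $\|Y_j\|_2\le(C/3+C')\sqrt\nu$ for a constant $C'\ge1$ independent of $C$. Taking $C=2C'$ proves (ii). The constants are chosen in the order $C,a,K$.
\end{proof}

\subsection{Placing the Game on the Line}
Let $\psi_j$ be the continuous function of period $B^j$ that vanishes on the first $49$ and the last $49$ slots of $[0,B^j]$, equals $B^{j-1}$ on the middle slot, and is linear on the other two slots. Its slopes are $0$ and $\pm1$. For active $j$, define the integer-valued function
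\[
\varphi_j(s)=\psi_j\big(B^{g(j)}\lfloor s/B^{g(j)}\rfloor\big).
\]
Let $\zeta(s)$ be $0$ if $\nu_0s$ is even and $1/2$ if it is odd. In a level-$h$ run, a token with clock $s$ is \emph{represented} by all points
\[
\zeta(s)+\sum_{j\text{ active}}\eps_j\varphi_j(s),\qquad\eps_j\in\{-1,1\},
\]
subject to one restriction. If the token descends from a side of a level-$j$ race and $s$ still lies in the closed slot of that race, then $\eps_j$ must be that side. After each step we request the set of all points that represent a token.

\begin{lemma}\label{lem:online}
Every online algorithm pays $\Omega(h^2B^h)$ in expectation on these requests.
\end{lemma}
\begin{proof}
Let a player always occupy a token represented by the algorithm's position. By Lemmas~\ref{lem:player} and~\ref{lem:growth}, it suffices to show that the algorithm pays at least as much as the player. If the player stays with an advancing token, the fractional part of the position changes by $1/2$.

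Suppose the player crosses a race of level $i$, and write $g=g(i)$ and $\ell=\ell(i)$. Let $s,\eps$ describe the old position and $s',\eps'$ the new one. Both clocks lie in the slot of this race, $\eps_i\ne\eps_i'$, and the abort rule ensures $|s-s'|\le B^{i-1}/(4\ell)+1$. The terms of $\zeta$ and of levels below $i$ change the position by at most $1/2+2\sum_{j<i}B^{j-1}\le B^{i-1}/10$. The remaining displacement is
\begin{equation}\label{eq:disp}
\sum_{j\ge i}(\eps_j-\eps_j')\varphi_j(s)+\sum_{j\ge i}\eps_j'\big(\varphi_j(s)-\varphi_j(s')\big),
\end{equation}
with both sums over active levels.

In the second sum, levels of later blocks contribute nothing. They have $g(j)\ge i$, so they round $s$ and $s'$ to the same value. Since $i-1\ge g+\ell$, the levels of the block of $i$ contribute at most
\[
\ell\big(|s-s'|+B^g\big)\le B^{i-1}/4+2\ell B^g\le B^{i-1}/2.
\]

The first sum has absolute value at least $2B^{i-1}$. This is clear if only the term of level $i$ is nonzero. Otherwise let $j>l\ge i$ be the two highest levels with nonzero terms. Positivity of $\varphi_j(s)$ and $\varphi_l(s)$ implies positivity of $\psi_j(s)$ and $\psi_l(s)$. So $s$ is at distance at least $49B^{l-1}$ from all multiples of $B^l$. These include the breakpoints of $\psi_j$, and hence $\psi_j(s)\ge49B^{l-1}$. Moreover, $\varphi_j(s)$ is a positive multiple of $B^{g(j)}$ within $B^{g(j)}$ of $\psi_j(s)$, so $2\varphi_j(s)\ge\psi_j(s)$. The term of level $j$ therefore has absolute value at least $49B^{l-1}$, while the others total at most $3B^{l-1}$.

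By~\eqref{eq:disp}, the algorithm moves at least $(2-\frac12-\frac1{10})B^{i-1}\ge B^{i-1}$.
\end{proof}

\begin{lemma}\label{lem:offline}
The offline cost of these requests is always $\cO(\sqrt h\,B^h)$.
\end{lemma}
\begin{proof}
Follow the ancestors of the final token. For each active $j$, they pass through one level-$j$ race in every period of $\psi_j$. Let $\eps_j(s)$ be their side in the period containing $s$. Staying at $\zeta(s)+\sum_j\eps_j(s)\varphi_j(s)$, where $s$ is the ancestor's clock, serves all requests. The cost is at most the total variation of this function, to which $\zeta$ contributes $\nu_0B^h/2$.

The contribution of a block with $\ell$ active levels is obtained by sampling the continuous function $\Psi=\sum_{j}\eps_j\psi_j$, summed over these levels. The derivatives $\eps_j\psi_j'$ are orthogonal in $L^2[0,B^h]$. Indeed, for $l<j$, the function $\eps_j\psi_j'$ is constant on each period of $\psi_l$, and $\eps_l\psi_l'$ has integral zero there. By Cauchy--Schwarz, $\int|\Psi'|\le\sqrt\ell\,B^h$. Summing over the blocks proves the lemma.
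\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lb}]
All requested points are multiples of $1/2$ in $[-B^h,B^h]$. The first and the last token are represented by $0$ alone. The maximum number $T_j$ of steps in a level-$j$ run satisfies $T_j\le(B+1)T_{j-1}+2$, so $T_h=\cO((B+1)^h)$. Take the largest $h$ of the form $2K(2^p-1)$ with $4B^h+1\le n$. Then $h=\Theta(\log n)$ and, for large $n$, $T_h\le n^2$. Scale and translate the points into $\{0,\dots,n-1\}$, and apply Lemmas~\ref{lem:online} and~\ref{lem:offline}.
\end{proof}

\subsection{Chasing Small Sets}
Independent repetitions of the sequence in Proposition~\ref{prop:lb} overcome any additive constant. Together with Proposition~\ref{prop:sets}, this proves the first part of Theorem~\ref{thm:line}.

For Theorem~\ref{thm:lb}, take $n=k$ and rescale $M$ to $[0,k+1]$. Add independent uniform noise from $[0,\beta]$ to every requested point, where $\beta=k^{-5}$. The result is $\sigma$-smooth because $\beta/(k+1)\ge k^{-7}$. The noise raises the offline cost by at most $2\beta$ per request. Conversely, an online algorithm for the noisy requests gives one for the exact requests, which generates the noise itself and pays at most $2\beta$ more per request. Both errors are $\cO(1)$ per repetition. So the ratio is still $\Omega(\log^{3/2}k)=\Omega(\log^{3/2}(k/\sigma))$. For any given algorithm, averaging lets us fix the exact sequence, and then the noisy requests are independent.

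\subsection{$k$-Server and $k$-Taxi}
We use the standard correspondence between $k$-server on $k+1$ points and chasing sets (see, e.g.,~\cite{BCR23}). Place servers on all points of $P=\{0,\dots,k\}$ except the starting point, and call the uncovered point the \emph{hole}. Replace each set request $S$ by $k$ passes through $P\setminus S$. Offline, the hole can follow a chasing solution at the same cost.

An online algorithm may be assumed to be lazy, so its servers stay on distinct points of $P$. If its hole enters $S$, it remains there until the passes end. Otherwise every pass costs at least $1$, for a total of at least $k$. A chasing algorithm can follow the hole and, in the second case, make a detour of length at most $2k$ to $S$. It pays at most three times as much as the server algorithm. This proves the second part of Theorem~\ref{thm:line}.

One repetition now has at most $k^4$ requests, so noise of width $\beta$ again changes both costs by $\cO(1)$ per repetition. This proves Theorem~\ref{thm:lb} for $k$-server. For $k$-taxi, replace each noisy request $a$ by $(a,a)$. Both marginals are $\sigma$-smooth, and the costs are those of the $k$-server instance. \qed

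\begin{thebibliography}{99}\small
\bibitem{BB00} A. Blum and C. Burch. On-line learning and the metrical task system problem. \emph{Machine Learning}, 2000.
\bibitem{BCR22} S. Bubeck, C. Coester, and Y. Rabani. Shortest paths without a map, but with an entropic regularizer. In \emph{FOCS}, 2022.
\bibitem{BCR23} S. Bubeck, C. Coester, and Y. Rabani. The randomized $k$-server conjecture is false! In \emph{STOC}, 2023.
\bibitem{BCLL21} S. Bubeck, M. B. Cohen, J. R. Lee, and Y. T. Lee. Metrical task systems on trees via mirror descent and unfair gluing. \emph{SIAM J. Comput.}, 2021.
\bibitem{Chen14} W. Chen. Settling the randomized $k$-sever conjecture on some special metrics. arXiv:1410.4955, 2014.
\bibitem{Chr26} N. Christianson. A linear lower bound for convex body chasing in every norm. arXiv:2610.32670, 2026.
\bibitem{CHP26} C. Coester, Y. Huang, and T.-Y. Poon. The online $k$-taxi problem is competitive on all metrics. arXiv:2611.06684, 2026.
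\bibitem{CKZ26} C. Coester, E. Koutsoupias, and M. Zbysi\'nski. The $k$-server conjecture is true. arXiv:2609.15979, 2026.
\bibitem{CL22} C. Coester and J. R. Lee. Pure entropic regularization for metrical task systems. \emph{Theory of Computing}, 2022.
\bibitem{CU25} C. Coester and J. Umenberger. Smoothed analysis of online metric problems. In \emph{ESA}, 2025. arXiv:2507.17834.
\bibitem{FM03} A. Fiat and M. Mendel. Better algorithms for unfair metrical task systems and applications. \emph{SIAM J. Comput.}, 2003.
\bibitem{GKP24} A. Gupta, A. Kumar, and D. Panigrahi. Poly-logarithmic competitiveness for the $k$-taxi problem. In \emph{SODA}, 2024.
\bibitem{KV05} A. Kalai and S. Vempala. Efficient algorithms for online decision problems. \emph{J. Comput. Syst. Sci.}, 2005.
\bibitem{KP95} E. Koutsoupias and C. H. Papadimitriou. On the $k$-server conjecture. \emph{J. ACM}, 1995.
\bibitem{OAI26} OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, \url{github.com/openai/math}, September 2026.
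\bibitem{Sel20} M. Sellke. Chasing convex bodies optimally. In \emph{SODA}, 2020.
\bibitem{ST04} D. A. Spielman and S.-H. Teng. Smoothed analysis of algorithms: Why the simplex algorithm usually takes polynomial time. \emph{J. ACM}, 2004.
\bibitem{Tal04} K. Talwar. Bypassing the embedding: Algorithms for low dimensional metrics. In \emph{STOC}, 2004.
\bibitem{Zin03} M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. In \emph{ICML}, 2003.
\end{thebibliography}

\end{document}
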